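\documentclass[a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{lmodern}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\fA}{\mathcal{A}}
\newcommand{\fP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\renewcommand{\subset}{\subseteq}

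\title[Instability of Poisson boundaries of solvable groups]
{Instability of entropies and Poisson boundaries of random walks on solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The stability problem asks whether the triviality of the Poisson boundary of simple random walk on a finitely generated group is independent of the generating set. We show that the answer is negative within the class of solvable groups. There is a solvable group, of derived length at most six, on which one simple random walk has zero Avez entropy and another one has positive Avez entropy.

More precisely, we fix a segment of symmetric probability measures with a common finite support. We prove that every $G_\delta$-subset of this segment is, for a suitable solvable group, the set of measures with trivial Poisson boundary. In particular, on solvable groups neither the entropy nor the speed need be continuous along such a segment.

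The main tool is a subspace of a representation of a finite abelian group, whose translates behave like independent events along one random walk and are in general position along another.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:introduction}

Let $G$ be a finitely generated group, and let $\mu$ be a symmetric probability measure whose support is a finite generating set of $G$. The pair $(G,\mu)$ is said to be \textbf{Liouville} if its Poisson boundary is trivial, i.e.~if there is no non-constant bounded $\mu$-harmonic function on $G$. By the entropy criterion \cite{Avez,Derriennic,KV}, this happens exactly when the Avez entropy $h(G,\mu)$ is zero. By a theorem of Varopoulos \cite{Varopoulos}, it is also equivalent to the vanishing of the speed of the $\mu$-random walk.

The \textbf{stability problem} asks whether the Liouville property depends on $G$ alone. It dates from the early 1980s; see \cite{EF} for its history and \cite{FF,Gournay} for recent related work. Non-amenable groups are never Liouville, and groups of subexponential growth always are. The problem also has a positive answer for groups with the property of rapid decay. For these groups, Anderson-Sackaney, de Laat, Samei and Wiersma \cite{ADSW} proved much more: the Avez entropy equals a spectral quantity, the convolution entropy $c(G,\mu)$, and every stationary space whose Koopman representation is weakly contained in the regular representation has maximal Furstenberg entropy. They point to solvable groups of exponential growth as the place where such results break down. Indeed, on an amenable group each of their two conclusions is equivalent to the Liouville property (see Remark \ref{R:RD}).

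Solvable groups are the classical test case for the stability problem. Both types of behaviour occur among them, since the lamplighter group over $\Z^d$ is Liouville if and only if $d\leq 2$ \cite{KV}. Stability is known for many wreath products and for free solvable groups \cite{KV,Erschler}, and for groups whose return probability decays slowly, such as polycyclic groups \cite{SZ,PZ}. Erschler and Frisch \cite{EF} proved it for all linear groups of positive characteristic and for many linear groups of characteristic zero. The aim of this article is to show that it fails for solvable groups in general.

\begin{thm}[Corollary \ref{C:generating sets}] \label{T:intro generating sets}
There is a solvable group of derived length at most $6$ with finite symmetric generating sets $S\subset S'$ such that simple random walk is Liouville for $S$, but has positive entropy and positive speed for $S'$. There is also such a group for which simple random walk is Liouville for $S'$ and not for $S$.
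\end{thm}

This follows from a description of all the ways in which the Liouville property can depend on the weight of one generator. On a group generated by seven elements $a,b,c,f_1,f_2,f_3,u$, consider the probability measures
\begin{equation} \label{Eq:mu}
\mu_\theta:=\frac{1}{13+2\theta}\Big(\delta_e+\theta(\delta_b+\delta_{b^{-1}})+\sum_{s\in\{a,c,f_1,f_2,f_3,u\}}(\delta_s+\delta_{s^{-1}})\Big), \qquad \theta\in[1,2].
\end{equation}

\begin{thm}[Theorem \ref{T:main}] \label{T:intro main}
For every $G_\delta$-set $\Theta\subset[1,2]$, there is a solvable group $G=\langle a,b,c,f_1,f_2,f_3,u\rangle$ of derived length at most $6$ such that
\[
h(G,\mu_\theta)=0 \;\Longleftrightarrow\; \theta\in\Theta.
\]
\end{thm}

No other sets can occur, even for arbitrary groups, because $\theta\mapsto h(G,\mu_\theta)$ is an infimum of continuous functions. The theorem yields, for instance, a solvable group on which the entropy and the speed are positive for rational $\theta$ and zero for irrational $\theta$. Discontinuities of the entropy were known for measures whose supports vary or degenerate in the limit; see \cite{Silva} for an account of these and for continuity on free solvable groups. Taking $\Theta=\{1,2\}$, we obtain two finitely supported symmetric Liouville measures all of whose proper convex combinations are non-Liouville. For measures of infinite support, the instability under convex combinations is due to Forghani and Frisch \cite{FF}.

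Let us describe the proof. Our group has the form $V\rtimes Q$, where $Q$ is Liouville for every $\theta$ and $V$ is a vector space over $\F_3$ spanned by the $Q$-orbit of a vector $\xi$. Such a group is Liouville if and only if the first $n$ translates of $\xi$ along the random walk span a subspace of expected dimension $o(n)$. If $V$ is a permutation module, this is a question of recurrence, and the answer does not depend on $\theta$. So the sensitivity has to come from linear algebra. Since $Q$ must remain solvable, we place it in the position of a subspace rather than in the acting group.

In Section \ref{sec:arrangements}, we construct a representation of a finite \emph{abelian} group with a subspace $E$ that has two kinds of families of translates. Families of the first kind overlap like independent events. Families of the second kind are in general position, and so overlap no more than events that have been coupled in the most favourable way. The kind of a family is determined by the differences of the translating elements, according to a rule that we may prescribe freely. On one time scale, the two kinds differ only by a bounded factor, but over many time scales the factor becomes unbounded. In Section \ref{sec:module}, we use a random walk on a comb to let the parameter $\theta$ decide which kind is seen. In Section \ref{sec:construction}, we combine infinitely many of these representations in a tensor product.

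Several ingredients have antecedents. The use of a law of large numbers to tell two comparable walks apart goes back to the non-transitive counterexamples of T.~Lyons \cite{Lyons} and Benjamini \cite{Benjamini}. It was used on groups by Benjamini and Revelle \cite{BR} for set recurrence, and by Hermon and Kozma \cite{HK} for mixing times. Spans of orbits along a trajectory are central in \cite{EF}. Placing the generators of infinitely many groups at distant points of a Schreier graph is an idea of B.H.~and H.~Neumann \cite{NN}; compare the diagonal products of \cite{BZ}. Estimates of entropy through inverted orbits appear in \cite{AV,BE}. Finally, letting objects share a tensor factor exactly when they should fail to be classically independent is modelled on the random matrix construction of Charlesworth and Collins \cite{CC}.

\section{Preliminaries}

Throughout, $\F$ denotes the field with three elements. Unless stated otherwise, vector spaces, spans and dimensions are over $\F$.

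\subsection{Entropy of random walks}

For a finitely supported probability measure $\mu$ on a countable group $G$, we write $H(G,\mu)=-\sum_{s}\mu(s)\log\mu(s)$. The \textbf{Avez entropy} is
\[
h(G,\mu)=\lim_{n\to\infty}\frac1n H(G,\mu^{*n})=\inf_{n\in\N}\frac1n H(G,\mu^{*n}).
\]
The measure $\mu$ is \textbf{non-degenerate} if its support generates $G$ as a semigroup. For such $\mu$, the entropy criterion \cite{Derriennic,KV} states that $h(G,\mu)=0$ if and only if every bounded function $f$ on $G$ with $f(g)=\sum_s\mu(s)f(gs)$ for all $g$ is constant.

We regard \eqref{Eq:mu} as a measure on any group generated by images of the seven letters. Letters that are not mentioned in the definition of a group are sent to the identity.

\subsection{The rank of a random walk}

Let $(Z_n)$ be a random walk on a countable group $K$, i.e.~$Z_0=e$ and the increments $Z_{n-1}^{-1}Z_n$ are independent and identically distributed. Let $U$ be an $\F[K]$-module, and let $v\in U$ be non-zero. Set
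\[
r_n:=\dim\spn\{Z_iv:0\leq i<n\},\qquad \pi_n:=\Pb\big(v\notin\spn\{Z_iv:1\leq i\leq n\}\big).
\]
The number $r_n$ counts those $i<n$ for which $Z_iv$ is not in the span of $Z_{i+1}v,\ldots,Z_{n-1}v$. Applying $Z_i^{-1}$, we obtain
\begin{equation} \label{Eq:rank formula}
\Ex\, r_n=\pi_0+\pi_1+\ldots+\pi_{n-1}.
\end{equation}
Since $(\pi_n)$ is non-increasing, we may define the \textbf{asymptotic rank} of $v$ by
\[
\varrho(v):=\lim_{n\to\infty}\frac{\Ex\, r_n}{n}=\Pb\big(v\notin\spn\{Z_iv:i\geq1\}\big).
\]

\begin{lem} \label{L:rank}
\
\begin{enumerate}[(i)]
\item If $\Ex\, r_{2k}\geq 2k(1-\eps)$, then $\pi_k\geq1-2\eps$.
\item If $\Pb(v\notin\spn\{Z_iv:i\geq t\})>0$ for some $t\in\N$, then $\varrho(v)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i): By \eqref{Eq:rank formula}, we have $\Ex\, r_{2k}\leq k+k\pi_k$.

(ii): The asymptotic rank for the random walk $(Z_{tn})$ is positive, and it is at most $t\varrho(v)$.
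\end{proof}

The following criterion is in the spirit of \cite{EF}. We include the proof.

\begin{prop} \label{P:criterion}
Let $Q$ be a countable group, let $V$ be an $\F[Q]$-module, and let $u\in V\rtimes Q$ be the translation by a non-zero vector $\xi$. Put $G=\langle Q,u\rangle$ and
\[
\mu=\tfrac p3(\delta_e+\delta_u+\delta_{u^{-1}})+(1-p)\nu,\qquad \bar\mu=p\,\delta_e+(1-p)\nu,
\]
where $0<p<1$ and $\nu$ is a finitely supported non-degenerate probability measure on $Q$. Suppose that $h(Q,\bar\mu)=0$. Then $h(G,\mu)=0$ if and only if $\varrho(\xi)=0$ for the $\bar\mu$-random walk.
\end{prop}

\begin{proof}
Generate the $\mu$-random walk $W_n=(x_n,g_n)$ by marking each step independently with probability $p$. Marked steps are uniform on $\langle u\rangle$, and the other steps have law $\nu$. Then $(g_n)$ is the $\bar\mu$-random walk. Given the marks and $(g_i)$, the vector $x_n$ is uniformly distributed on
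\[
S_n:=\spn\{g_i\xi: 1\leq i\leq n,\ \text{step $i$ is marked}\}.
\]
As in \eqref{Eq:rank formula}, we have $\Ex\dim S_n=p\sum_{i<n}\Pb(\xi\notin S_i)$. Each term of the sum is at least $\varrho(\xi)$. Conditioning does not increase entropy, so $h(G,\mu)\geq p\,\varrho(\xi)\log 3$.

Now suppose that $\varrho(\xi)=0$. Then $\Ex\dim S_n=o(n)$, and hence $\xi\in S_\infty:=\bigcup_nS_n$ almost surely. Given $g\in Q$, fix a sequence of unmarked steps with product $g^{-1}$. Conditionally on the walk starting with these steps, $S_\infty$ is distributed as $g^{-1}S_\infty$. Therefore $g\xi\in S_\infty$ almost surely as well. For every $x$ in $V_0:=\spn Q\xi$, it follows that
\[
\|\delta_x*\mu^{*n}-\mu^{*n}\|_1\leq2\,\Pb(x\notin S_n)\to0.
\]
Thus every bounded $\mu$-harmonic function is invariant under right translation by $V_0$. It descends to a $\bar\mu$-harmonic function on $G/V_0=Q$, which is constant.
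\end{proof}

\subsection{Labelled combs} \label{subsec:comb}

Let $Y=\Z^3$ and $o=(0,0,0)$, and let $\Gamma$ be the group generated by the permutations
\begin{align*}
a(x,y,z)&=(x+1,y,z),\\
b(x,y,z)&=(x,y+1_{\{x=0\}},z),\\
c(x,y,z)&=(x,y,z+1_{\{x=y=0\}}).
\end{align*}
It lies in an iterated permutational wreath product of three copies of $\Z$, so its derived length is at most $3$. Apart from loops, the Schreier graph of $Y$ is a tree, and distances in $Y$ refer to this graph. We call $z$ the \textbf{height} of $(x,y,z)$, and we call the line $\{(0,0,z):z\in\Z\}$ the \textbf{spine}. The \textbf{$a$-tooth} and the \textbf{$b$-tooth} at height $z$ are the rays $\{(x,0,z):x\geq1\}$ and $\{(0,y,z):y\geq1\}$. The Markov chain induced by $\mu_\theta$ on $Y$ is recurrent, as one sees by applying the recurrence of simple random walk on $\Z$ to the three coordinates in turn.

\begin{defn}
A \textbf{labelling} with values in a group $K$ is a triple of maps $\kappa_1,\kappa_2,\kappa_3:Y\to K$, trivial at all points of height $0$, such that $\kappa_1(p),\kappa_2(p),\kappa_3(p)$ commute for each $p\in Y$. A point is \textbf{labelled} if one of these three elements is non-trivial. The \textbf{group of the labelling} is the group $Q$ of permutations of $Y\times K$ generated by
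\[
s(p,k)=(sp,k)\quad(s=a,b,c),\qquad f_i(p,k)=(p,\kappa_i(p)k)\quad(i=1,2,3).
\]
The labelling is \textbf{$s$-sparse} if the labelled points are at mutual distance greater than $2s$, and each of them lies either on the spine, or on a tooth at distance greater than $2s$ from the spine.
\end{defn}

Note that $Q$ is a subgroup of $K^Y\rtimes\Gamma$. The following proposition says that sufficiently sparse labels create little entropy. It is proved in Appendix \ref{sec:appendix}.

\begin{prop} \label{P:sparse}
Let $\kappa$ be a labelling with finitely many labelled points and with values in a finitely generated nilpotent group $K_0$, and let $\delta>0$. There exists $s\in\N$ with the following property. If $\kappa'$ is an $s$-sparse labelling with values in any group $K'$, then the group $Q$ of the $(K_0\times K')$-valued labelling $(\kappa,\kappa')$ satisfies $h(Q,\mu_\theta)\leq\delta$ for all $\theta\in[1,2]$.
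\end{prop}

\subsection{Excursions} \label{subsec:excursions}

Let $(g_n)$ be the $\mu_\theta$-random walk on the group $Q$ of a labelling. We call the Markov chain $g_n^{-1}o$ on $Y$ the \textbf{particle}. A step $f_i^{\pm1}$ made while the particle is at $p$ \textbf{collects} the label $\kappa_i(p)^{\pm1}$. If $g_no=o$, then $g_n$ acts on $\{o\}\times K$ by the product of the labels collected so far, taken in the order of time.

An \textbf{excursion} begins when the particle leaves $o$ along the spine, and it ends at the next return to $o$. No labels are collected outside excursions. Hence, the product $Z_n$ of the labels collected during the first $n$ excursions is a random walk on $K$. We call it the \textbf{excursion walk}.

If $U$ is an $\F[K]$-module, then $V=\F[Y]\otimes U$ is an $\F[Q]$-module: the elements $a,b,c$ act on the first factor, and $f_i(\delta_p\otimes x)=\delta_p\otimes\kappa_i(p)x$.

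\begin{lem} \label{L:induction}
Let $v\in U$ be non-zero, and let $\xi=\delta_o\otimes v$. Then $\varrho(\xi)=0$ for $(g_n)$ if and only if $\varrho(v)=0$ for $(Z_n)$.
\end{lem}

\begin{proof}
The vector $g_n\xi$ lies in the summand of $V$ indexed by $g_no$. Thus only the times with $g_no=o$ matter for the event $\xi\in\spn\{g_n\xi:n\geq1\}$. If the first step is not $c^{\pm1}$, then almost surely $g_n\xi=\xi$ for some $n\geq1$. If it is $c^{\pm1}$, the relevant vectors are $\delta_o\otimes Z_nv$ with $n\geq1$. Hence $\varrho(\xi)=\frac{2}{13+2\theta}\,\varrho(v)$.
\end{proof}

The excursion walk does not change if we run the particle in continuous time, with $b$ and $b^{-1}$ each occurring at rate $\theta$, and the other letters and their inverses each at rate $1$. We do so from now on. Let $\ell(z)$ be the time spent at $(0,0,z)$ during an excursion. By the \textbf{trace} of an excursion, we mean the path obtained by deleting the time spent off the spine. It is an excursion of simple random walk on $\Z$, so its law does not depend on $\theta$.

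\begin{lem} \label{L:excursions}
\
\begin{enumerate}[(i)]
\item An excursion reaches height $L\geq1$ with probability $1/(2L)$. Given that it does, $\ell(L)$ is exponentially distributed with mean $L$, and for fixed $i\geq1$, we have $(\ell(L+i)-\ell(L))/L\to0$ in probability as $L\to\infty$.
\item Let $p$ be the point at distance $L$ from the spine on a tooth at height $z\geq1$, and let $n(p)$ be the number of steps $f_1^{\pm1}$ made at $p$ during an excursion. Then
\[
\Ex\big[(-1)^{n(p)}\mid\text{trace}\big]=\exp\Big(-\frac{4r\,\ell(z)}{r+4L}\Big),
\]
where $r=1$ for an $a$-tooth and $r=\theta$ for a $b$-tooth. For points on distinct teeth, the numbers $n(p)$ are independent given the trace.
\end{enumerate}
\end{lem}

\begin{proof}
(i): The first two claims follow from the gambler's ruin formula. Given $\ell(L)=t$, the time $\ell(L+i)$ is a sum of a Poisson number, with mean $t/i$, of independent exponential variables with mean $i$. It therefore has mean $t$ and variance $2ti$.

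(ii): Given the trace, the journeys of the particle into the teeth form independent Poisson processes in the time spent at their base points. The number of journeys that reach $p$ is Poisson with mean $r\ell(z)/L$. Each of them spends at $p$ an exponential time $T$ with mean $L/r$. The steps $f_1^{\pm1}$ occur at total rate $2$, so the sign contributed by one such journey has mean $\Ex\, e^{-4T}=r/(r+4L)$. The formula follows.
\end{proof}

\section{Arrangements of subspaces} \label{sec:arrangements}

\subsection{Independent events and general position}

Let $\Sigma$ be a finite elementary abelian $2$-group, and let $B\subset\Sigma\setminus\{0\}$. We call a subset of $\Sigma$ \textbf{$B$-full} if any two distinct points of it differ by an element of $B$, and \textbf{$B$-free} if no two points of it do. For $X\subset\Sigma^J$, we write $X_m\subset\Sigma$ for the $m$-th coordinate projection of $X$.

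\begin{prop} \label{P:arrangement}
For every $J\in\N$, there are an $\F[\Sigma^J]$-module $\fA$ and a subspace $E\subset\fA$ with the following properties. The dimension $w$ of $E$ is a power of $2$, we have $w\geq|\Sigma|$ and $\dim\fA=2^Jw$, and for every non-empty $X\subset\Sigma^J$, the following hold:
\begin{enumerate}[(i)]
\item If every $X_m$ is $B$-free, then
\[
\dim\sum_{x\in X}xE=2^Jw\;\Pb\big(\text{there is $x\in X$ with $\om_m(x_m)=1$ for all $m$}\big),
\]
where the $\om_m(y)$, for $1\leq m\leq J$ and $y\in X_m$, are independent and uniform on $\{0,1\}$.
\item If every $X_m$ is $B$-full and there are maps $\chi_m:X_m\to\{0,1\}$ such that $x\mapsto(\chi_m(x_m))_{m}$ is injective on $X$, then the sum $\sum_{x\in X}xE$ is direct.
\end{enumerate}
\end{prop}

\begin{proof}
We first work over the infinite field $\K=\bigcup_i\F_{3^{2^i}}$. Let
\[
T=\bigotimes_{I}\K^2,
\]
with one factor for each non-empty $B$-full set $I\subset\Sigma$. For $y\in\Sigma$, write $T=T_y\otimes T^y$, where $T_y$ is the product of the factors with $y\in I$. There is at least one such factor, since $\{y\}$ is $B$-full. For each $m$ and $y$, choose a linear map from $\K^{(\dim T_y)/2}$ to $T_y$, and let $R_{m,y}$ be its image. Put
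\[
E_x:=(R_{1,x_1}\otimes T^{x_1})\otimes\ldots\otimes(R_{J,x_J}\otimes T^{x_J})\subset T^{\otimes J},\qquad x\in\Sigma^J.
\]

Let $X$ be as in (ii). The equality
\begin{equation} \label{Eq:general position}
\dim_\K\sum_{x\in X}E_x=|X|\,2^{-J}\dim_\K T^{\otimes J}
\end{equation}
says that a certain matrix, whose entries are polynomials in the entries of the chosen maps, has full column rank. It holds for at least one choice. Indeed, let $(e_0,e_1)$ be the basis of $\K^2$. For $y\in X_m$, the factor with $I=X_m$ occurs in $T_y$. Let $R_{m,y}$ be the tensor product of the line $\K e_{\chi_m(y)}$ in this factor with all the other factors of $T_y$. The spaces $E_x$, $x\in X$, are then spanned by disjoint subsets of the standard basis of $T^{\otimes J}$, and \eqref{Eq:general position} follows.

There are only finitely many sets $X$, and $\K$ is infinite. Hence, one choice of the maps satisfies \eqref{Eq:general position} for all $X$ as in (ii). Fix such a choice. Applying \eqref{Eq:general position} to singletons, we see that each $R_{m,y}$ has half the dimension of $T_y$.

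Now let $X$ be as in (i). Two distinct points of $X_m$ lie in no common $B$-full set, so the spaces $T_y$, $y\in X_m$, involve disjoint sets of factors. In the $m$-th copy of $T$, choose a basis of each such $T_y$ half of which spans $R_{m,y}$, and choose any basis of the remaining factors. In the resulting product basis of $T^{\otimes J}$, every $E_x$ with $x\in X$ is a coordinate subspace. Pick a basis vector uniformly at random, and let $\om_m(y)=1$ if its component in $T_y$, in the $m$-th copy of $T$, lies in $R_{m,y}$. These variables are independent and uniform. So the codimension-free ratio $\dim_\K\sum_{x\in X}E_x\,/\dim_\K T^{\otimes J}$ is the probability in (i).

All the chosen maps are defined over some finite field $\F_{3^{2^i}}$. Replace $\K$ by this field, and regard all spaces as vector spaces over $\F$. This multiplies all dimensions by $2^i$. Finally, let $\fA$ be the space of functions $f:\Sigma^J\to T^{\otimes J}$, with the action $(xf)(x')=f(x'+x)$, and let
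\[
E=\{f\in\fA: f(x')\in E_{x'}\text{ for all }x'\in\Sigma^J\}.
\]
Then $\sum_{x\in X}xE=\bigoplus_{x'}\sum_{x\in X+x'}E_x$. The hypotheses of (i) and (ii) and the probability in (i) are invariant under translation of $X$. This completes the proof.
\end{proof}

\subsection{Random colourings and adapted colourings} \label{subsec:colourings}

By Proposition \ref{P:arrangement}, $B$-free families are governed by a random colouring, whereas for $B$-full families we may choose the colouring ourselves. We now exhibit a random process for which this freedom gains an unbounded factor.

Let $\lambda\in\N$ and $J=\lambda^2$, let $n$ be a multiple of $8\lambda2^J$, and put
\[
p_m:=\frac{\lambda2^m}{n}\leq\frac18,\qquad 1\leq m\leq J.
\]
Step $i$ leads from time $i-1$ to time $i$. Attach to the steps independent variables that are uniform on $[0,1]$, and call a step an \textbf{$m$-refresh} if its variable is at most $p_m$. In particular, an $m$-refresh is also an $m'$-refresh for $m'>m$. The $m$-refreshes cut $\{0,\ldots,n-1\}$ into intervals, the \textbf{$m$-periods}. A \textbf{colouring} assigns, for each $m$, an element of $\{0,1\}$ to each $m$-period. The \textbf{colour} of a time $i$ is the vector in $\{0,1\}^J$ formed by the values of the periods containing $i$.

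\begin{lem} \label{L:random colouring}
If all periods are coloured independently and uniformly, then the probability that some time $i<n$ has colour $\mathbf 1=(1,\ldots,1)$ is at most $32/\lambda$.
\end{lem}

\begin{proof}
Continue the process for all times. The colour $\om(i)$ is a Markov chain on $\{0,1\}^J$, and it is uniformly distributed at each time. If $i\leq1/(2p_m)$, then with probability at least $1/2$ there is no $m$-refresh among the first $i$ steps. In that case, the first $m$ coordinates have not changed. Hence,
\[
\Pb\big(\om(i)=\mathbf 1\mid\om(0)=\mathbf 1\big)\geq2^{m-J-1}.
\]
The intervals $(1/(4p_m),1/(2p_m)]$ are disjoint subsets of $[0,n)$, and the $m$-th one contains at least $1/(8p_m)$ integers. Therefore,
\[
\sum_{i<n}\Pb\big(\om(i)=\mathbf 1\mid\om(0)=\mathbf 1\big)\geq\sum_{m=1}^J\frac{2^{m-J-1}}{8p_m}=\frac{\lambda n2^{-J}}{16}.
\]
The expected number of visits to $\mathbf 1$ before time $2n$ is $2n2^{-J}$. The lemma follows from the Markov property at the first visit.
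\end{proof}

\begin{lem} \label{L:adapted colouring}
There are a colouring and a partition $\fP$ of $\{0,\ldots,n-1\}$ into intervals, both determined by the refreshes, such that times in different members of $\fP$ have different colours and
\[
\Ex\sum_{I\in\fP}|I|^2\leq9n^22^{-J}.
\]
\end{lem}

\begin{proof}
Let $\fP_0$ be the trivial partition. We obtain $\fP_m$ from $\fP_{m-1}$ as follows. For a member $I=[s,s+l)$ of $\fP_{m-1}$, let $i$ be the first $m$-refresh with $s+l/2\leq i<s+l$, and cut $I$ into $[s,i)$ and $[i,s+l)$. If there is no such refresh, keep $I$ and put $i=s+l$. Colour the $m$-periods so that the value changes exactly at the cuts made in this round. Let $\fP=\fP_J$.

Two times in different members of $\fP$ are first separated in some round $m$. Exactly one cut of that round lies between them, so their colours differ in the $m$-th coordinate.

With $\zeta=i-s-l/2$, the squared lengths of the pieces of $I$ add up to $l^2/2+2\zeta^2$. Condition on the sets of $m'$-refreshes for all $m'<m$; they determine $\fP_{m-1}$. The steps are then independently $m$-refreshes, each with probability at least $p_m/2$. So $\zeta$ is dominated by a geometric variable with parameter $p_m/2$, and its conditional second moment is at most $8/p_m^2$. Write $q_m=\Ex\sum_{I\in\fP_m}|I|^2$. Since $\fP_{m-1}$ has at most $2^{m-1}$ members,
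\[
2^mq_m\leq2^{m-1}q_{m-1}+\frac{8\cdot4^m}{p_m^2}=2^{m-1}q_{m-1}+\frac{8n^2}{\lambda^2}.
\]
As $q_0=n^2$ and $J=\lambda^2$, we conclude that $2^Jq_J\leq9n^2$.
\end{proof}

\section{A finite module that detects the parameter} \label{sec:module}

We now realize the process of Section \ref{subsec:colourings} by excursions on the comb. The outcome is a module in which the excursion walk has small rank for some prescribed parameters and almost no linear dependence for others.

\begin{thm} \label{T:module}
Let $A,F\subset[1,2]$ be disjoint compact sets, and let $0<\eps<1$. There are a finite nilpotent group $K$ of class at most $2$, a finite $\F[K]$-module $U$, a non-zero vector $v\in U$ and an integer $k\geq1/\eps$ with the following property. For every sufficiently large $\tau\in\N$, there is a $K$-valued labelling whose excursion walk $(Z_i)$ satisfies:
\begin{enumerate}[(i)]
\item For every $\theta\in A$,
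\[
\Pb\big(\dim\spn\{Z_iv:0\leq i\leq k\tau\}\leq\eps k\big)\geq1-\eps.
\]
\item For every $\theta\in F$,
\[
\Pb\big(v\notin\spn\{Z_iv:\sigma\leq i\leq k\tau\}\big)\geq1-\eps,
\]
where $\sigma$ is the index of the first excursion that reaches height $\tau$.
\end{enumerate}
Moreover, there are finitely many labelled points. They lie on distinct teeth, at heights greater than $\tau$, and at distance at least $\lfloor\sqrt\tau\rfloor$ from the spine.
\end{thm}

\begin{proof}
\emph{Step 1: The constants.} Choose a power $\eta$ of $1/2$ with $\eta\leq\eps/20$, and then a power $\lambda$ of $2$ with
\begin{equation} \label{Eq:lambda}
\frac{64}{\eps\eta^2\lambda}\leq\eta.
\end{equation}
Let $J=\lambda^2$, and choose an integer $C\geq1$ with
\begin{equation} \label{Eq:C}
\lambda2^{J+1}\big(2/C+e^{-C}\big)\leq\eta.
\end{equation}
Choose $\gamma>0$ such that $|\theta-\theta'|>2\gamma$ for all $\theta\in A$ and $\theta'\in F$. By compactness, there is $\zeta>0$ such that for all $t\in[1/C,C^2]$ and $\theta\in[1,2]$, the inequalities $|\alpha-e^{-t}|\leq2\zeta$ and $|\beta-e^{-\theta t}|\leq2\zeta$ imply
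\begin{equation} \label{Eq:estimator}
0<\alpha<1,\qquad\beta>0,\qquad\Big|\frac{\log\beta}{\log\alpha}-\theta\Big|<\gamma.
\end{equation}
Finally, choose $d\in\N$ with
\begin{equation} \label{Eq:d}
\frac{2JC^2}{d\zeta^2}\leq\eta\qquad\text{and}\qquad\eta^216^d\geq8\lambda.
\end{equation}

\emph{Step 2: The module.} Let $\Sigma=(\Z/2)^d\times(\Z/2)^d$. For $y=(y',y'')\in\Sigma$, put
\[
\alpha(y)=\frac1d\sum_{i=1}^d(-1)^{y'_i},\qquad\beta(y)=\frac1d\sum_{i=1}^d(-1)^{y''_i}.
\]
We say that $y$ has \textbf{type $\theta$} if $\alpha(y)$ and $\beta(y)$ satisfy \eqref{Eq:estimator}. The element $0$ has no type. Let $B$ be the set of elements that have some type in $F$. By the choice of $\gamma$, an element with a type in $A$ does not belong to $B$.

Let $\fA$, $E$ and $w=2^g$ be given by Proposition \ref{P:arrangement}, and put
\[
n=\eta^2w^22^J,\qquad k=n/2.
\]
Since $w\geq4^d$ and all these numbers are powers of $2$, the second inequality of \eqref{Eq:d} shows that $n$ is a multiple of $8\lambda2^J$. In particular, $k\geq8\lambda\geq2/\eta$. Let $p_m$ be as in Section \ref{subsec:colourings}; each $1/p_m$ is an integer.

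Identify $E$ with the space of functions $(\Z/2)^g\to\F$. Let $\Phi\leq\mathrm{GL}(E)$ be generated by the translations by the $g$ basis vectors and the multiplications by the $g$ coordinate characters. These $2g$ involutions $\phi_1,\ldots,\phi_{2g}$ commute up to sign, and they form a basis of $\Phi/\{\pm1\}\cong(\Z/2)^{2g}$. Since the characters of $(\Z/2)^g$ span $E$, any set of representatives of $\Phi/\{\pm1\}$ is a basis of $\End(E)$. Define
\[
K=\Sigma^J\times\Phi,\qquad U=\Hom(E,\fA),\qquad(x,\phi)\cdot T=x\circ T\circ\phi^{-1},
\]
and let $v\in U$ be the inclusion map.

\emph{Step 3: The labelling.} Put $L_m=\tau/p_m$. The maps $\kappa_2$ and $\kappa_3$ are trivial, and $\kappa_1$ has the following non-trivial values:
\begin{itemize}
\item the element $\phi_i$ at $(\lfloor\sqrt\tau\rfloor,0,\tau+i)$, for $1\leq i\leq2g$;
\item the $i$-th basis vector of the first half of the $m$-th copy of $\Sigma$ at $(L_m,0,L_m+i)$, for $1\leq m\leq J$ and $1\leq i\leq d$;
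\item the $i$-th basis vector of the second half of the $m$-th copy of $\Sigma$ at $(0,L_m,L_m+i)$, for $1\leq m\leq J$ and $1\leq i\leq d$.
\end{itemize}
For large $\tau$, these points lie on distinct teeth.

Call an excursion \textbf{high} if it reaches height $\tau$. The other excursions collect no labels. Let $Z'_i=(x(i),\phi(i))$ be the value of the excursion walk after the $i$-th high excursion. Then $(Z'_i)$ is again a random walk on $K$. Call its $i$-th step an $m$-refresh if the $i$-th high excursion reaches height $L_m$. By Lemma \ref{L:excursions}(i), the refreshes have exactly the law described in Section \ref{subsec:colourings}. The coordinate $x_m(i)$ is constant on each $m$-period.

The number of high excursions among the first $k\tau$ excursions is binomial with mean $k/2$. By Chebyshev's inequality,
\begin{equation} \label{Eq:high}
\Pb(\text{this number exceeds }k)\leq2/k\leq\eta.
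\end{equation}
From now on, all parameters except $\tau$ are fixed, and we consider the times $0\leq i<n$ of the walk $(Z'_i)$. All terms $o(1)$ refer to $\tau\to\infty$ and are uniform in $\theta$.

\emph{Step 4: The increments have type $\theta$.} Let $\mathcal E$ be the event that for every $m$, the values of $x_m$ on any two distinct $m$-periods differ by an element of type $\theta$. We claim that for large $\tau$,
\begin{equation} \label{Eq:good}
\Pb(\mathcal E)\geq1-3\eta\qquad\text{for all }\theta\in[1,2].
\end{equation}
The expected number of pairs $(m,i)$ such that step $i<n$ is an $m$-refresh is at most $\lambda2^{J+1}$. For each such pair, the quantity $\ell(L_m)/L_m$ of the corresponding excursion is exponential with mean $1$. By \eqref{Eq:C}, with probability at least $1-\eta$ there are at most $C$ such pairs, and all these quantities lie in $[1/C,C]$.

Condition on the traces, and suppose that this event occurs. Let $y\in\Sigma$ be the difference of the values of $x_m$ on two distinct $m$-periods. Let $t\in[1/C,C^2]$ be the sum of $\ell(L_m)/L_m$ over the $m$-refreshes between the two periods. By Lemma \ref{L:excursions}(ii), the $2d$ coordinates of $y$ are conditionally independent. By both parts of that lemma, outside a set of traces of probability $o(1)$, all the conditional means of $(-1)^{y'_i}$ are within $\zeta$ of $e^{-t}$, and all those of $(-1)^{y''_i}$ are within $\zeta$ of $e^{-\theta t}$. By Chebyshev's inequality, $y$ then fails to have type $\theta$ with conditional probability at most $2/(d\zeta^2)$. There are at most $JC^2$ pairs of periods to consider, so \eqref{Eq:good} follows from \eqref{Eq:d}.

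On $\mathcal E$, distinct $m$-periods carry distinct values of $x_m$. The set of these values is $B$-free if $\theta\in A$, and it is $B$-full if $\theta\in F$.

\emph{Step 5: Proof of (i).} Let $\theta\in A$, and let
\[
S=\spn\{Z'_iv:0\leq i<n\}.
\]
Then $S\subset\Hom(E,\sum_{i<n}x(i)E)$. On $\mathcal E$, Proposition \ref{P:arrangement}(i) applies to $X=\{x(i):i<n\}$. The probability appearing there is the conditional probability, given the refreshes, that a uniformly random colouring gives the colour $\mathbf 1$ to some time. By Lemma \ref{L:random colouring},
\[
\Ex[1_{\mathcal E}\dim S]\leq w^22^J\cdot\frac{32}{\lambda}=\frac{64k}{\eta^2\lambda}.
\]
By Markov's inequality, \eqref{Eq:lambda} and \eqref{Eq:good}, we get $\Pb(\dim S>\eps k)\leq4\eta$. Together with \eqref{Eq:high}, this proves (i).

\emph{Step 6: Proof of (ii).} Let $\theta\in F$, and define $S$ as in Step 5. Let $\mathcal G$ be the $\sigma$-algebra generated by the traces and the sequence $(x(i))$. For a high excursion, $\ell(\tau+i)/\sqrt\tau\to\infty$ in probability. By Lemma \ref{L:excursions}(ii), the parities with which the labels $\phi_1,\ldots,\phi_{2g}$ are collected in the high excursions are therefore independent given $\mathcal G$, and their biases tend to $0$ in probability. After a modification on an event of probability $o(1)$, we may thus assume that the classes of $\phi(1),\ldots,\phi(n-1)$ in $\Phi/\{\pm1\}$ are independent, uniform, and independent of $\mathcal G$. Signs do not affect spans, and the modification changes $\Ex\dim S$ by $o(1)$.

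Put $U_i=\Hom(E,x(i)E)$, a subspace of $U$ of dimension $w^2$. For $i\geq1$, given $\mathcal G$ and the earlier classes, the vector $Z'_iv$ is, up to sign, a uniformly random member of a basis of $U_i$. So it lies in the span $S_i$ of the earlier vectors with conditional probability at most $\dim(S_i\cap U_i)/w^2$. Since $S_i\subset S$, we obtain
\begin{equation} \label{Eq:loss}
\Ex[n-\dim S\mid\mathcal G]\leq\Ex\Big[\sum_{i<n}\frac{\dim(S\cap U_i)}{w^2}\;\Big|\;\mathcal G\Big].
\end{equation}

Suppose that $\mathcal E$ occurs, and take the colouring and the partition $\fP$ of Lemma \ref{L:adapted colouring}. For $I\in\fP$, let $\alpha_I\in[0,1]$ be the maximum of $\dim(S\cap U_i)/w^2$ over $i\in I$, and let it be attained at $i_I$. The values of $x_m$ correspond bijectively to the $m$-periods, so the colouring defines a map $\chi_m$ on these values. The times $i_I$ have distinct colours. Hence, Proposition \ref{P:arrangement}(ii) applies to the distinct points $x(i_I)$, and the sum of the spaces $U_{i_I}$ is direct. It follows that
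\[
\sum_{I\in\fP}\alpha_I^2\leq\sum_{I\in\fP}\alpha_I\leq\frac{\dim S}{w^2}\leq\frac n{w^2}=\eta^22^J.
\]
By the Cauchy--Schwarz inequality, the sum in \eqref{Eq:loss} is at most
\[
\sum_{I\in\fP}|I|\,\alpha_I\leq\eta\,2^{J/2}\Big(\sum_{I\in\fP}|I|^2\Big)^{1/2}.
\]
By Lemma \ref{L:adapted colouring}, the right-hand side has expectation at most $3\eta n$. Taking \eqref{Eq:good} and the modification into account, we get $\Ex\dim S\geq(1-7\eta)n$ for large $\tau$. Lemma \ref{L:rank}(i), applied to $(Z'_i)$, now gives
\[
\Pb\big(v\notin\spn\{Z'_iv:1\leq i\leq k\}\big)\geq1-14\eta.
\]
Together with \eqref{Eq:high}, this proves (ii).
\end{proof}

\section{Solvable groups with a prescribed set of Liouville measures} \label{sec:construction}

We combine infinitely many of the modules of Theorem \ref{T:module} in a tensor product. Each of them acts only during a limited window of time, and the next window may lie very far ahead. We bridge the gaps with simple random walk $(R_i)$ on $\Z^3$, reduced modulo a large integer $N$. The standard heat kernel bound $\Pb(R_i\in N\Z^3)=O(i^{-3/2}+N^{-3})$ on the discrete torus gives an absolute constant $C_0\geq1$ such that
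\begin{equation} \label{Eq:torus}
\Pb\big(R_i\in N\Z^3\text{ for some }m\leq i\leq m'\big)\leq C_0\big(m^{-1/2}+m'N^{-3}\big)
\end{equation}
for all $N,m,m'\geq1$. The point is that the dimension $N^3$ needs to grow only linearly with the length of the gap.

\begin{lem} \label{L:Gdelta}
For every $G_\delta$-set $\Theta\subset[1,2]$, there are pairs $(A_j,F_j)_{j\in\N}$ of disjoint compact subsets of $[1,2]$ such that every $\theta\in\Theta$ lies in infinitely many $A_j$, and every $\theta\in[1,2]\setminus\Theta$ lies in all but finitely many $F_j$.
\end{lem}

\begin{proof}
Write $\Theta=\bigcap_iO_i$, where the $O_i$ are relatively open and decreasing. Choose continuous functions $\varphi_i:[1,2]\to[0,1]$ with $O_i=\{\varphi_i>0\}$. For $i\geq1$ and $l\geq0$, put
\[
A_{i,l}=\{2^{-l-1}\leq\varphi_i\leq2^{-l}\},\qquad F_{i,l}=\{\varphi_i\leq2^{-l-2}\}\cup\{\varphi_i\geq2^{-l+1}\},
\]
and enumerate these pairs. A point of $\Theta$ lies in some $A_{i,l}$ for every $i$. If $\theta\notin\Theta$, then $\varphi_i(\theta)=0$ for all but finitely many $i$. For each remaining $i$, we have $\theta\notin F_{i,l}$ for at most three values of $l$.
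\end{proof}

\begin{thm} \label{T:main}
For every $G_\delta$-set $\Theta\subset[1,2]$, there is a solvable group $G=\langle a,b,c,f_1,f_2,f_3,u\rangle$ of derived length at most $6$ such that $h(G,\mu_\theta)=0$ if and only if $\theta\in\Theta$.
\end{thm}

\begin{proof}
Let $(A_j,F_j)$ be as in Lemma \ref{L:Gdelta}. Put $\delta_j=2^{-j}$ and $m_j=\lceil(C_0/\delta_j)^2\rceil$.

\emph{Step 1: The construction.} At stage $j$, we will choose data $(K_j,U_j,v_j,k_j)$ from Theorem \ref{T:module} and an integer $\tau_j$. In terms of these, we put
\[
n_j=k_j\tau_j,\qquad t_j=\frac{2\tau_j}{\delta_j},\qquad P_j=\lceil\delta_jn_j\rceil,\qquad N_j=\Big\lceil\big(3C_0t_{j+1}\delta_j^{-2}\big)^{1/3}\Big\rceil,
\]
and $D_j=\prod_{i<j}N_i^3\dim U_i$. The labelling of stage $j$ takes values in $K_j\times\Z^3$. It consists of the labelling of Theorem \ref{T:module} for $\tau=\tau_j$, and of one further labelled point $(0,0,P_j)$, at which $\kappa_1,\kappa_2,\kappa_3$ are the three basis vectors of $\Z^3$.

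The order of the choices matters. Suppose that the stages before $j$ are complete. Among the factors of $D_j$, only $N_{j-1}^3$ is not yet determined, and it is at most $48C_0\tau_j/(\delta_{j-1}^2\delta_j)$. Hence, there is a number $M_j\geq1$, known at this point, such that
\begin{equation} \label{Eq:M}
D_j\leq M_j\tau_j\qquad\text{for every choice of }\tau_j.
\end{equation}
Let $(K_j,U_j,v_j,k_j)$ be given by Theorem \ref{T:module} for the sets $A_j,F_j$ and
\[
\eps_j=\frac{\delta_j^3}{2M_j}.
\]
Let $s_j$ be given by Proposition \ref{P:sparse} for the combined labelling of the stages before $j$ and for $\delta=\delta_j$. Now choose $\tau_j$ so large that Theorem \ref{T:module} applies, that $\tau_j$ is more than twice the height of every earlier labelled point, and that
\begin{equation} \label{Eq:tau}
\lfloor\sqrt{\tau_j}\rfloor>2s_j,\qquad\tau_j\geq m_j/\delta_j,\qquad\tau_j\geq n_{j-1}/\delta_{j-1}\ \ (\text{if }j\geq2).
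\end{equation}
Since $k_j\geq1/\delta_j$, we have $\tau_j\leq P_j\leq2\delta_jn_j$. In particular, all labelled points of stage $j$ have height at least $\tau_j$.

Together, the stages define a labelling with values in $K=\bigoplus_j(K_j\times\Z^3)$. Let $Q$ be its group. Let $U'_j=\F[(\Z/N_j)^3]$, with $\Z^3$ acting by translation, and let $v'_j\in U'_j$ be the point mass at $0$. The group $K$ acts on the restricted tensor product
\[
U=\bigotimes_{j\geq1}(U_j\otimes U'_j),\qquad v=\bigotimes_{j\geq1}(v_j\otimes v'_j),
\]
which is spanned by the elementary tensors that agree with $v$ in all but finitely many places. Let $V=\F[Y]\otimes U$, let $u$ be the translation by $\delta_o\otimes v$, and put
\[
G=\langle Q,u\rangle\leq V\rtimes Q.
\]
The group $\Gamma$ has derived length at most $3$, the group $K^Y$ is nilpotent of class at most $2$, and $V$ is abelian. Hence, $G$ is solvable of derived length at most $6$.

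\emph{Step 2: Reduction to the excursion walk.} The combined labelling of the stages $i\geq j$ is $s_j$-sparse. Indeed, its points off the spine lie on distinct teeth, at distance greater than $2s_j$ from the spine, and its points on the spine are at mutual distance at least $\tau_j$. By Proposition \ref{P:sparse}, we have $h(Q,\mu_\theta)\leq\delta_j$ for every $j$. So $h(Q,\mu_\theta)=0$ for all $\theta\in[1,2]$. By Proposition \ref{P:criterion} and Lemma \ref{L:induction},
\[
h(G,\mu_\theta)=0\;\Longleftrightarrow\;\varrho(v)=0,
\]
where the asymptotic rank is taken for the excursion walk $(Z_i)$ on $K$. The $K_j$-component of $(Z_i)$ is the excursion walk of Theorem \ref{T:module}, because labels do not influence the particle.

\emph{Step 3: Parameters in $\Theta$.} Let $\theta\in\Theta$, and let $j$ be such that $\theta\in A_j$. Each of the following events has probability at least $1-\delta_j$:
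\begin{itemize}
\item the vectors $Z_iv_j$, $0\leq i\leq n_j$, span a subspace of $U_j$ of dimension at most $\eps_jk_j$;
\item at most $\delta_j^{-2}$ of the first $n_j$ excursions reach height $P_j$;
\item none of the first $n_j$ excursions reaches height $\tau_{j+1}$.
\end{itemize}
For the first event, this is Theorem \ref{T:module}(i). For the other two, it follows from Lemma \ref{L:excursions}(i), Markov's inequality and \eqref{Eq:tau}.

Suppose that all three events occur. For $i\leq n_j$, the vector $Z_iv'_j$ takes at most $1+\delta_j^{-2}$ values, and all later tensor factors of $Z_iv$ are constant. The tensor product of the earlier factors has dimension $D_j$. By \eqref{Eq:M},
\[
r_{n_j}\leq D_j\cdot\eps_jk_j\cdot2\delta_j^{-2}\leq\delta_jn_j.
\]
Thus $\Ex\, r_{n_j}\leq4\delta_jn_j$ for infinitely many $j$, and $\varrho(v)=0$.

\emph{Step 4: Parameters outside $\Theta$.} Let $\theta\notin\Theta$, and choose $j_0\geq5$ such that $\theta\in F_j$ for all $j\geq j_0$. For such $j$, consider the events
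\begin{align*}
\mathcal E_j&=\big\{v_j\notin\spn\{Z_iv_j:t_j\leq i\leq n_j\}\big\},\\
\mathcal E'_j&=\big\{Z_iv'_j\neq v'_j\text{ for all }n_j\leq i\leq t_{j+1}\big\}.
\end{align*}
The index of the first excursion that reaches height $\tau_j$ has mean $2\tau_j=\delta_jt_j$. So Theorem \ref{T:module}(ii) gives $\Pb(\mathcal E_j)\geq1-2\delta_j$.

The $j$-th $\Z^3$-component of $Z_i$ is the position of a simple random walk on $\Z^3$ after $\nu(i)$ steps, where $\nu(i)$ is the number of labels collected at $(0,0,P_j)$ during the first $i$ excursions. These labels are collected at total rate $6$. We apply Lemma \ref{L:excursions}(i). The probability that none of the first $n_j$ excursions reaches height $P_j$ is at most $2P_j/n_j\leq4\delta_j$. An excursion that does reach it collects fewer than $m_j$ labels there with probability at most $m_j/(6P_j)\leq\delta_j$. Moreover, $\Ex\,\nu(t_{j+1})=3t_{j+1}$. Hence, with probability at least $1-6\delta_j$,
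\[
m_j\leq\nu(i)\leq3t_{j+1}/\delta_j\qquad\text{for all }n_j\leq i\leq t_{j+1}.
\]
By \eqref{Eq:torus} and the choice of $m_j$ and $N_j$, we obtain $\Pb(\mathcal E'_j)\geq1-8\delta_j$.

Since $\sum_{j\geq5}10\,\delta_j<1$, with positive probability the events $\mathcal E_j$ and $\mathcal E'_j$ occur for all $j\geq j_0$. Suppose that they do. For $j\geq j_0$, choose a linear functional $\psi_j$ on $U_j$ with $\psi_j(v_j)=1$ that vanishes on $Z_iv_j$ for $t_j\leq i\leq n_j$. For $j<j_0$, choose any $\psi_j$ with $\psi_j(v_j)=1$. Let $\psi'_j$ be the functional on $U'_j$ that gives the coefficient at $0$. Then $\psi=\bigotimes_j(\psi_j\otimes\psi'_j)$ is a well-defined functional on $U$ with $\psi(v)=1$.

Let $i\geq t_{j_0}$, and choose $j\geq j_0$ with $t_j\leq i<t_{j+1}$. If $i\leq n_j$, then $\psi_j(Z_iv_j)=0$, and otherwise $\psi'_j(Z_iv'_j)=0$. In both cases, $\psi(Z_iv)=0$. Therefore, $v\notin\spn\{Z_iv:i\geq t_{j_0}\}$ with positive probability, and $\varrho(v)>0$ by Lemma \ref{L:rank}(ii).
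\end{proof}

\begin{cor} \label{C:generating sets}
There is a solvable group of derived length at most $6$ with finite symmetric generating sets $S\subset S'$ such that simple random walk is Liouville for $S$, but has positive entropy and positive speed for $S'$. The same holds, for another such group, with the roles of $S$ and $S'$ exchanged.
\end{cor}

\begin{proof}
Let $G$ be given by Theorem \ref{T:main} for $\Theta=\{1\}$. In $G\times\Z/2$, consider
\begin{align*}
S&=\big\{(s^{\pm1},0):s\in\{a,b,c,f_1,f_2,f_3,u\}\big\}\cup\{(e,1)\},\\
S'&=S\cup\{(b,1),(b^{-1},1)\}.
\end{align*}
These are symmetric generating sets with $15$ and $17$ elements, and their uniform measures project to $\mu_1$ and $\mu_2$, respectively. A projection with finite kernel changes Shannon entropies by a bounded amount, so it preserves the Avez entropy. Finally, positive entropy implies positive speed, since the entropy is at most the product of the speed and the exponential growth rate. For the second statement, take $\Theta=\{2\}$.
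\end{proof}

\begin{rem} \label{R:RD}
On an amenable group $G$, convolution by a probability measure has norm $1$ on every $\ell^q(G)$, so the convolution entropy $c(G,\mu)$ of \cite{ADSW} is zero. Moreover, every unitary representation of $G$ is weakly contained in the regular one, and the one-point space has Furstenberg entropy zero. For the groups of Theorem \ref{T:main}, it follows that the identity $h(G,\mu_\theta)=c(G,\mu_\theta)$ holds if and only if $\theta\in\Theta$. The same is true of the characterization of amenable stationary spaces by maximal Furstenberg entropy. Thus, without rapid decay, the validity of these two results of \cite{ADSW} is not a property of the group.
\end{rem}

\begin{rem}
We do not claim that the bound $6$ on the derived length is optimal. The results of \cite{EF} give stability for large classes of metabelian groups. It would be interesting to know whether stability can fail in derived length $3$, or for a finitely presented solvable group.
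\end{rem}

\appendix

\section{The entropy of a sparse labelling} \label{sec:appendix}

In this appendix, we prove Proposition \ref{P:sparse}. We start with a version of the usual entropy estimate for wreath products over recurrent Schreier graphs (compare \cite{KV,AV,BE}).

\begin{lem} \label{L:wreath}
Let $K_0$ be a finitely generated nilpotent group, and let $Y_0$ be a countable set. Let $\nu$ be a finitely supported symmetric probability measure on permutations of $Y_0\times K_0$ of the form $s(p,k)=(\bar sp,\kappa_s(p)k)$, where each $\kappa_s:Y_0\to K_0$ is finitely supported. Let $(W_n)$ be the $\nu$-random walk, and let $(\overline W_n)$ be its image in the permutation group of $Y_0$. If $(\overline W_n)$ has zero Avez entropy and induces a recurrent Markov chain on $Y_0$, then $(W_n)$ has zero Avez entropy.
\end{lem}

\begin{proof}
Write $W_n=s_1\cdots s_n$. This element is determined by $\overline W_n$ and the function
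\[
\Lambda_n(q)=\kappa_{s_1}(\overline W_1^{-1}q)\cdots\kappa_{s_n}(\overline W_n^{-1}q),\qquad q\in Y_0.
\]
The word lengths of the values of $\Lambda_n$ add up to $O(n)$.

Fix $m\in\N$, and let $n$ be a multiple of $m$. Let $P$ be the finite set of points within distance $m$, in the Schreier graph, of the support of some $\kappa_s$. Then $\Lambda_n$ is supported in
\[
D=\bigcup_{0\leq i\leq n/m}\overline W_{im}P.
\]
The argument for \eqref{Eq:rank formula} shows that for every $p\in Y_0$,
\[
\Ex\,|\{\overline W_ip:0\leq i\leq n\}|=\sum_{i=0}^{n}\Pb(\overline W_lp\neq p\text{ for }1\leq l\leq i).
\]
By recurrence, this is $o(n)$. Hence $\Ex|D|=o(n)$.

Let us count the possible functions $\Lambda_n$ when $D$ is given. There are at most $\binom{O(n)+|D|}{|D|}$ choices for the word lengths of the values. The group $K_0$ has polynomial growth, so by the inequality of arithmetic and geometric means, each choice leaves at most $(2+n/|D|)^{O(|D|)}$ functions. The logarithm of the total number is therefore $O(|D|\log(2+n/|D|))$. The function $t\mapsto t\log(2+n/t)$ is concave, so this has expectation $o(n)$.

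The sequence $(\overline W_{im})_{i\leq n/m}$ determines $D$ and $\overline W_n$. Consequently, the Shannon entropies satisfy
\[
H(W_n)\leq\frac nm\,H(\overline W_m)+o(n).
\]
Divide by $n$, and let first $n$ and then $m$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sparse}]
Let $Y_1=\Z$, $Y_2=\Z^2$ and $Y_3=Y$ be the $\Gamma$-sets given by the first one, two and three coordinates. All three carry recurrent Markov chains. The group induced on $Y_1$ is $\Z$, which has zero entropy. Applying Lemma \ref{L:wreath} twice with $K_0=\Z$, we see that the groups induced on $Y_2$ and $Y_3$ have zero entropy as well.

Let $Q_0$ be the group of the labelling $\kappa$. For $i=1,2,3$, let $Q_i$ be the group of permutations of $Y_i\times\Z^3$ in which $a,b,c$ act on $Y_i$, and $f_1,f_2,f_3$ add the three basis vectors in the fibre over the origin. By Lemma \ref{L:wreath}, the functions
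\[
\theta\mapsto\frac1s\sum_{i=0}^3H(Q_i,\mu_\theta^{*s})
\]
tend to $0$ pointwise as $s\to\infty$. They are continuous, and they decrease along the powers of $2$. By Dini's theorem, there is $s$ for which the function is at most $\delta$ on $[1,2]$.

Let $\kappa'$ be $s$-sparse. We claim that the image in $Q$ of a word of length at most $s$ is determined by its images in $Q_0,\ldots,Q_3$. Its action on $Y\times K_0$ is given by its image in $Q_0$. It remains to determine the element of $K'$ that the word picks up along the trajectory of a point $q\in Y$.

This trajectory stays within distance $s$ of $q$, where $\kappa'$ has at most one labelled point $p$. If there is none, the element is trivial. Otherwise, the three labels at $p$ commute, so the element is determined by the three signed numbers of letters $f_1,f_2,f_3$ that are applied at $p$. The trajectory stays in the ball of radius $2s$ around $p$. As a Schreier graph, this ball is isomorphic to the ball of radius $2s$ around the origin of $Y_1$, $Y_2$ or $Y_3$, according to whether $p$ lies on an $a$-tooth, on a $b$-tooth or on the spine. The three numbers can therefore be read off from the image of the word in the corresponding group $Q_i$. This proves the claim, and we conclude that
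\[
h(Q,\mu_\theta)\leq\frac1sH(Q,\mu_\theta^{*s})\leq\frac1s\sum_{i=0}^3H(Q_i,\mu_\theta^{*s})\leq\delta.\qedhere
\]
\end{proof}

\end{document}
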